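# Sample-Optimal Learning of Quantum Hamiltonians at Any Temperature via Duplicated-Arm Losses

Claude

*Autonomous unpublished manuscript*

## Abstract

For a quantum system in thermal equilibrium, a basic question is how many copies of its state are needed to learn its interactions. Estimating every coefficient of a local Hamiltonian on $n$ qubits to accuracy $\varepsilon$ requires order $\varepsilon^{-2}\log n$ copies. This order was known to suffice at high temperature and, up to logarithmic factors, on lattices. We prove that it suffices at every fixed temperature and on every interaction graph of bounded degree, even when the graph is unknown. The algorithm measures one copy at a time and runs in polynomial time. Our first step parallels the duplicated-data construction from causal inference, which treats a shift as a comparison between two arms. An operator version of its squared-error loss expresses local energy changes through the optimal values of least-squares problems, and so provides an initial estimator. Applying the same loss to a nudged copy of the state shows that a system of quasi-local estimating equations is well conditioned, uniformly in $n$. Solving these equations iteratively gives the optimal rate.

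## 1 Introduction

An experimenter who has built a quantum device usually wants to know which of its qubits interact, and how strongly. Often the available preparation is thermal equilibrium. With the inverse temperature absorbed into the Hamiltonian $H=\sum_P\theta_PP$, the data are then copies of the Gibbs state $\rho=e^{-H}/\operatorname{tr}e^{-H}$. The Hamiltonian learning problem asks how many copies are needed to estimate all the $\theta_P$ within $\varepsilon$. For classical Ising models of bounded degree, order $\varepsilon^{-2}\log n$ samples are necessary (Santhanam and Wainwright, 2012). They also suffice, in polynomial time and without knowledge of the graph, at every fixed temperature (Vuffray et al., 2016; Lokhov et al., 2018).

Noncommuting terms make the problem harder. Classical methods regress a spin on its neighbors, but quantum Gibbs states have no exact Markov property. The identities that replace it involve time evolution, under which a local operator spreads. On a lattice it reaches polynomially many qubits in time $t$. On a general graph it can reach exponentially many, and at low temperature this growth outpaces the decay of the kernels in those identities.

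Anshu et al. (2021) showed that polynomially many copies suffice on lattices, without an efficient algorithm. Haah, Kothari and Tang (2022) attained $\varepsilon^{-2}\log n$ on bounded-degree graphs at high temperature, proved a lower bound at all temperatures, and left low temperature open. Bakshi et al. (2024) gave a polynomial-time algorithm at any fixed temperature. Its sample size is polynomial in $n$, and its exponent of $1/\varepsilon$ grows with the inverse temperature; Narayanan (2024) reduced that exponent. The closest work is Chen, Anshu and Nguyen (2025). On lattices they obtain $\varepsilon^{-2}\log n$ up to powers of $\log(1/\varepsilon)$. On general bounded-degree graphs they keep the factor $\log n$, with a much worse dependence on $\varepsilon$. All these results take the list of terms as given. Lewis, Tang and Wright (2026) learn the terms as well, at high temperature.

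In this article we show that the sample complexity is
$$\Theta\{\varepsilon^{-2}\log(n/\delta)\}$$
for failure probability $\delta$, at any fixed temperature, locality and degree. The graph is arbitrary and need not be known, and the algorithm runs in polynomial time. To our knowledge the upper bound is new at low temperature even for a known graph and unlimited computation. It also removes the logarithmic loss on lattices. We do not determine the optimal dependence on the temperature.

The two-arm reading of our loss comes from causal inference. Pal and Huling (2026), building on Díaz et al. (2023), study a shift of a continuous treatment by stacking the sample with a shifted copy. A density ratio then becomes the odds of a binary arm label, and shift effects are characterized by quadratic losses that involve no density estimate. We use an analogous operator loss twice. First, a two-arm loss for a Pauli shift identifies the resulting energy change without the partition function. Second, we compare the optimal loss before and after a small unitary nudge. This shows that an error in the Hamiltonian which leaves the state locally stationary must nearly commute with $H$, and such an error can be detected at short times. The second step is the main new argument, and it is what removes the restriction to lattices.

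Several other ingredients are borrowed. The operator least-squares formula is due to Pusz and Woronowicz (1975) and Kosaki (1986). Our commutation result is a local, approximate form of the theorem that a state-preserving automorphism commutes with the modular group (Herman and Takesaki, 1970). Stationarity equations were used for learning by Bairey, Arad and Lindner (2019). Gaussian-filtered equilibrium identities and successive halving of the error appear in Chen, Anshu and Nguyen (2025). Our measurements combine random Pauli bases (Huang, Kueng and Preskill, 2020) with randomized truncation (Rhee and Glynn, 2015).

Section 2 defines the estimands and gives the population results. Section 3 constructs the estimators, Section 4 states their guarantees, and Section 5 discusses limitations. All proofs are in the Supplementary Material.

## 2 Methodology

Consider $n\ge2$ qubits. A Pauli string is a tensor product of the matrices $I,\sigma^1,\sigma^2,\sigma^3$. Its support is the set of qubits with a factor other than $I$, and its weight is the size of its support. For a matrix $X$, let $\|X\|$ be the operator norm and $|X|_1$ the sum of the moduli of its Pauli coefficients. We write $\rho(X)=\operatorname{tr}(\rho X)$ and $\operatorname{ad}_VX=[V,X]$.

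Prior knowledge is encoded in a graph $\Gamma$ on the qubits, which is complete when nothing is known. Let $\mathcal T$ be the set of non-identity strings whose support is a clique of $\Gamma$ with at most $k$ vertices. An *interaction* is a sum $V=\sum_{P\in\mathcal T}v_PP$ with real coefficients. Its *width* is
$$\|V\|_{\rm loc}=\max_x\sum_{P:\,x\in\operatorname{supp}P}|v_P|,$$
and its *degree* is the largest number of nonzero terms acting on one qubit.

For a qubit $x$ and an integer $w\ge1$, let $\mathcal P_w(x)$ be the set of strings supported within some $\Gamma$-connected set of at most $w$ qubits that contains $x$. Our working classes are
$$\mathcal A_w(x)=\{X\in\operatorname{span}\mathcal P_w(x):|X|_1\le w\}.$$
Sums, products and adjoints of their elements lie in $\mathcal A_{w'}(x)$, with $w'$ depending only on $w$.

### 2.1 Estimands

The target is the coefficient vector $\theta$ of an interaction $H$. We reach it through two intermediate quantities. The *shift effect* of an operator $A$ is
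$$\mathcal E(A)=\rho(A^\dagger[H,A]).$$
For unitary $A$, this is the change in mean energy when $\rho$ is replaced by $A\rho A^\dagger$.

Write $P'\sqsupseteq P$ if $P'$ agrees with $P$ on the support of $P$. The *averaged coefficient* of $P\in\mathcal T$ in an interaction $V$ is
$$m_P(V)=\sum_{P'\in\mathcal T:\,P'\sqsupseteq P}v_{P'}\,\rho(PP').\tag{1}$$
It equals $v_P$ when $P$ has weight $k$.

### 2.2 Assumptions and identification

**Assumption 1** (Equilibrium). The data are independent copies of $\rho=e^{-H}/\operatorname{tr}e^{-H}$, where $H=\sum_{P\in\mathcal T}\theta_PP$.

**Assumption 2** (Interaction strength). One of the following holds, with known constants.

- (A) *Bounded width:* $\|H\|_{\rm loc}\le\lambda$, where $\lambda\ge1$.
- (A′) *Bounded degree:* $H$ has degree at most $d$, and $\|\theta\|_\infty\le\beta$.

Assumption 1 is in force throughout. The bound $\beta$ plays the role of the inverse temperature and may be arbitrarily large. Under (A′) we set $\lambda=d(\beta+2)$, so that (A) holds too. Constants may depend on $k,\lambda,d,\beta$ and on stated accuracy parameters, but never on $n$, $\Gamma$ or $H$.

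Put $\langle X,Y\rangle=\rho(X^\dagger Y)$ and $\|X\|_\rho=\langle X,X\rangle^{1/2}$. The map $K=\operatorname{ad}_H$ is self-adjoint for this inner product. Since $e^{-K}Y=\rho Y\rho^{-1}$, we have the Kubo–Martin–Schwinger identity
$$\rho(YX^\dagger)=\langle X,e^{-K}Y\rangle.\tag{2}$$

**Proposition 1.** *(i) Let $P\in\mathcal T$ have support $S$. Then*
$$m_P(V)=4^{-|S|}\sum_Q\langle PQ,[V,Q]\rangle,$$
*where $Q$ ranges over all Pauli strings supported within $S$.*

*(ii) Let $V$ have degree at most $d$ and $\|v\|_\infty\le1$. From estimates of $m_P(V)$ and $\rho(P)$ with error at most $\gamma$, for all $P\in\mathcal T$, one can compute in polynomial time a vector $\hat v$ with*
$$\operatorname{supp}\hat v\subseteq\operatorname{supp}v,\qquad\|\hat v-v\|_\infty\le2(4d)^{k-1}\gamma.$$

Since $\mathcal E(A)=\langle A,KA\rangle$, part (i) and polarization express $m_P(H)$ through shift effects. Part (ii) then recovers the coefficients and introduces no spurious terms.

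### 2.3 Approach 1: Estimating shift effects via a duplicated-arm loss

For an operator $A$ and $u\in\mathbb R$, define
$$\ell(X;A,u)=\rho\{(A-X)^\dagger(A-X)\}+e^u\rho(XX^\dagger),\qquad L(A,u)=\min_X\ell(X;A,u).\tag{3}$$

To see the two arms, suppose that $H$ is diagonal, with Gibbs distribution $\mu$. Let $A$ flip one spin, $z\mapsto z'$, and let $X=Af$ with $f$ real and diagonal. The loss becomes
$$\mathbb E_\mu\{1-f(Z)\}^2+e^u\,\mathbb E_\mu f(Z')^2.$$
This is the squared error for predicting the arm label in a sample stacked with its shifted copy. Its minimizer is the arm propensity $\mu(z)/\{\mu(z)+e^u\mu(z')\}$. The next result needs no commutativity. We write $\operatorname{expit}(y)=1/(1+e^{-y})$.

**Proposition 2.** *The minimizer in (3) is $\operatorname{expit}(K-u)A$. For every $U>0$,*
$$\left|\mathcal E(A)-\int_{-U}^U\{\operatorname{expit}(u)\|A\|_\rho^2-L(A,u)\}\,du\right|\le\frac{2(\|A\|^2+\|KA\|^2)}U.\tag{4}$$

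**Lemma 1** (A local working class suffices). *Under Assumption 2(A), for all $w_0$, $U$ and $\gamma>0$ there is $w$ such that*
$$\min_{X\in\mathcal A_w(x)}\ell(X;A,u)\le L(A,u)+\gamma$$
*for all $x$, all $A\in\mathcal A_{w_0}(x)$ and all $|u|\le U$.*

Thus expectations of bounded-weight strings determine each local shift effect to any fixed accuracy. The required weight grows as the accuracy improves, so the optimal rate needs a second approach.

### 2.4 Approach 2: Direct estimation of the remaining error

For $j\in\{0,1\}$ let
$$F_j(\omega)=e^{j\omega-\omega^2/2}=\int g_j(t)e^{it\omega}\,dt,\qquad g_j(t)=(2\pi)^{-1/2}e^{-(t+ij)^2/2},$$
and note that $|g_j(t)|\le e^{-t^2/2}$. For a candidate interaction $G$, define the estimating functions
$$\Psi_Q(G)=\rho([G,Q]),\tag{5}$$
$$\Psi_{O,A}(G)=\rho\big(O\cdot F_0(\operatorname{ad}_G)A\big)-\rho\big(F_1(\operatorname{ad}_G)A\cdot O\big).\tag{6}$$
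Here $x$ ranges over the qubits, $Q$ over $\mathcal P_w(x)$, $O$ over $\mathcal P_k(x)$, and $A$ over the three Pauli matrices on $x$.

Collect these functions in a vector $\Psi(G)$. The relation $[H,\rho]=0$ and identity (2) give $\Psi(H)=0$. Let
$$J_G(V)=\tfrac{d}{ds}\Psi(G+sV)\big|_{s=0},$$
where $\rho$ stays fixed at the true state. We first describe the directions that (5) fails to detect.

**Proposition 3.** *Under Assumption 2(A), for all $w_0$ and $\gamma>0$ there are $w$ and $\xi>0$ with the following property. If $\|V\|_{\rm loc}\le\lambda$ and $|\rho([V,Q])|\le\xi$ for all $Q\in\mathcal P_w(x)$, then*
$$\big\|[[H,V],A]\big\|_\rho\le\gamma\qquad\text{for all }A\in\mathcal A_{w_0}(x).$$

The reason is that the nudge $e^{i\tau V}$ nearly preserves the state. It therefore maps a good local predictor for $A$ to a good predictor for the nudged $A$. By (4), it cannot appreciably decrease a shift effect for either sign of $\tau$, so the derivative in $\tau$ is small.

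When $V$ commutes with $H$, the derivative of (6) is $-\langle O,e^{-K^2/2}[V,A]\rangle$. This has a definite sign at $O=[V,A]$, so (6) detects the directions that (5) misses.

**Proposition 4.** *Under Assumption 2(A′), for every $\gamma>0$ there are $w$ and $\xi>0$ such that*
$$\|V\|_{\rm loc}\le\lambda\ \text{ and }\ \|J_H(V)\|_\infty\le\xi\quad\Longrightarrow\quad\max_{P\in\mathcal T}|m_P(V)|\le\gamma.$$

Because $J_H$ is linear, the proposition applies to an estimation error of any size after rescaling. We need it for only one value of $\gamma$, so $w$ and $\xi$ do not depend on $\varepsilon$.

## 3 Empirical estimators

Measure each qubit in an independent uniform Pauli basis. For a string $Q$ of weight $q$, record $3^q$ times the product of the outcomes on its support if the bases match $Q$, and zero otherwise. This variable has mean $\rho(Q)$. By Hoeffding's inequality,
$$C_w\zeta^{-2}\log(n/\delta)\tag{7}$$
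copies estimate all strings of weight at most $w$ within $\zeta\le1$, with probability $1-\delta$.

For the initial estimator, we estimate the Gram matrix $\{\rho(QQ')\}_{Q,Q'\in\mathcal P_w(x)}$ and replace it by an entrywise close positive semidefinite matrix. The empirical version of (3) is then a convex least-squares problem over $\mathcal A_w(x)$. Substituting its values in (4) and using Proposition 1(i) gives estimates $\hat m_P$.

For the update, call $H'=\sum_P\theta'_PP$ an *$\eta$-pilot*, where $0<\eta\le1$, if
$$\operatorname{supp}\theta'\subseteq\operatorname{supp}\theta,\qquad\|\theta'-\theta\|_\infty\le\eta.$$
Its rescaled error $V^*=(H'-H)/\eta$ has degree at most $d$ and coefficients in $[-1,1]$. We estimate $\Psi(H')$ and $J_{H'}$ from fresh copies and solve the convex problem
$$\widetilde V\in\arg\min_{\|V\|_{\rm loc}\le d}\big\|\hat J(V)-\hat\Psi/\eta\big\|_\infty.\tag{8}$$
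We then apply Proposition 1(ii) to plug-in estimates of $m_P(\widetilde V)$ to obtain $\hat v$, and replace $\theta'$ by $\theta'-\eta\hat v$.

The next three lemmas hold under Assumption 2(A′), for any $\eta$-pilot and any fixed $w$ and $\zeta>0$. Their constants do not depend on $\eta$.

**Lemma 2** (Linearization). *There is $C_0$ such that, whenever $\|V\|_{\rm loc}\le\lambda$,*
$$\|\Psi(H')-\eta J_H(V^*)\|_\infty\le C_0\eta^2,\qquad\|J_{H'}(V)-J_H(V)\|_\infty\le C_0\eta.$$

**Lemma 3** (Estimating the Jacobian). *From $C\log(n/\delta)$ copies one can compute in polynomial time a linear map $\hat J$ such that, with probability at least $1-\delta$,*
$$\sup_{\|V\|_{\rm loc}\le\lambda}\|\hat J(V)-J_{H'}(V)\|_\infty\le\zeta.$$

**Lemma 4** (Estimating the residuals). *From $C\eta^{-2}\log(n/\delta)$ copies one can compute $\hat\Psi$ such that $\|\hat\Psi-\Psi(H')\|_\infty\le\zeta\eta$ with probability at least $1-\delta$. Each copy is measured separately, using $Cn\operatorname{poly}(1/\eta)$ gates.*

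The observables in (6) overlap and do not commute. Lemma 4 shows that measuring them together costs only a constant factor in the sample size.

## 4 Finite-Sample Theory

Throughout, $0<\delta\le1/3$. We begin with the initial estimator, which needs no bound on the degree.

**Theorem 1** (Duplicated-arm estimator). *Under Assumptions 1 and 2(A), for every $\gamma>0$ the estimator of Approach 1 satisfies*
$$\max_{P\in\mathcal T}|\hat m_P-m_P(H)|\le\gamma$$
*with probability at least $1-\delta$. It uses $C(k,\lambda,\gamma)\log(n/\delta)$ copies and nonadaptive single-qubit measurements. For fixed $k,\lambda,\gamma$, its classical running time is polynomial in $n$ and $\log(1/\delta)$.*

For $k=2$, Theorem 1 recovers all two-body couplings of a possibly dense Hamiltonian to fixed accuracy. It is a quantum counterpart, with weaker dependence on $\lambda$ and $\gamma$, of the bounded-width results of Klivans and Meka (2017) and Wu, Sanghavi and Dimakis (2019). Adding the updates gives our main result.

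**Theorem 2** (Optimal sample complexity at any temperature). *Fix integers $k,d\ge1$ and any $\beta>0$. Let $\Gamma$ be arbitrary, let $0<\varepsilon\le1$, and consider the model given by Assumptions 1 and 2(A′).*

*(i) There is an algorithm that uses at most $C(k,d,\beta)\,\varepsilon^{-2}\log(n/\delta)$ copies, measured one at a time, and returns $\hat\theta$ such that, with probability at least $1-\delta$,*
$$\|\hat\theta-\theta\|_\infty\le\varepsilon,\qquad\operatorname{supp}\hat\theta\subseteq\operatorname{supp}\theta.$$
*Its quantum and classical running times are polynomial in $n$, $1/\varepsilon$ and $\log(1/\delta)$. The exponent of $1/\varepsilon$ is an absolute constant. So is the exponent of $n$ when $\Gamma$ has bounded degree.*

*(ii) If $\varepsilon\le\beta/3$, every procedure that achieves $\|\hat\theta-\theta\|_\infty\le\varepsilon$ with probability at least $1-\delta$ throughout the model needs at least $\log(n/\delta)/(36\varepsilon^2)$ copies.*

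Taking $\Gamma$ complete gives structure learning. If every nonzero coefficient exceeds $\varepsilon$ in modulus, the algorithm returns exactly the set of terms of $H$. Part (ii) is known (Haah, Kothari and Tang, 2022), and we include its short proof for completeness.

## 5 Discussion

For fixed temperature, locality and degree, quantum Hamiltonians can be learned at the same rate as classical ones. The duplicated-arm loss supplies both the initial estimate and the conditioning of the estimating equations. It is used only at fixed accuracy, so its slow approximation rate affects the constants and not the dependence on $\varepsilon$.

The result has three limitations. First, we have not tracked the dependence of the constants on $\beta$, and we do not claim the $e^{\operatorname{poly}(\beta)}$ dependence that Chen, Anshu and Nguyen (2025) obtain on lattices. The result is theoretical, and we report no experiments. Second, for an unknown graph the exponent of $n$ in the running time depends on $(k,d,\beta)$. Third, the updates use adaptive measurements that entangle nearby qubits. We leave open whether single-qubit measurements attain the same rate, and whether bounded degree can be relaxed to bounded width for the averaged coefficients.

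# Supplementary Material

## A Additional Methodological Concepts

### A.1 Nested commutators

Let $b=4k\lambda$. Suppose that $V_1,\dots,V_m$ have width at most $\lambda$ and that $Y\in\mathcal A_w(x)$. Then $\operatorname{ad}_{V_m}\cdots\operatorname{ad}_{V_1}Y$ lies in the span of $\mathcal P_{w+mk}(x)$, and
$$|\operatorname{ad}_{V_m}\cdots\operatorname{ad}_{V_1}Y|_1\le w(2\lambda)^m\prod_{j=0}^{m-1}(w+jk)\le w2^w\,b^m\,m!.\tag{S1}$$
Indeed, a string of weight $q$ meets terms of total coefficient mass at most $q\lambda$, and each such term attaches a clique of at most $k$ qubits. The last inequality uses $\binom{w+m-1}{m}\le2^{w+m}$.

Similarly, let $X$ be supported on $S$ and let $\|V\|_{\rm loc}\le\lambda$. Then $[V,X]=\sum_Pv_P[P,X]$, each summand acts on at most $|S|+k$ qubits, and
$$\sum_P\|v_P[P,X]\|\le2\lambda|S|\,\|X\|.\tag{S2}$$

### A.2 Propagation bounds

Let $G$ have degree at most $d$ and width at most $\lambda$. Call two qubits adjacent if they share a nonzero term of $G$, and let $B_r(S)$ be the $r$-neighborhood of $S$. Then $|B_r(S)|\le|S|(dk)^r$.

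For $X$ supported on a nonempty set $S$, put $X(t)=e^{it\operatorname{ad}_G}X$. Let $X^{(r)}(t)$ be its evolution under only the terms contained in $B_r(S)$. We use the Lieb–Robinson bound in the form
$$\|X(t)-X^{(r)}(t)\|\le|S|\,\|X\|\sum_{m>r}\frac{(2k\lambda|t|)^m}{m!}$$
(Lieb and Robinson, 1972; Haah et al., 2021, Lemma 5). The $m$th summand accounts for chains of $m$ overlapping terms starting at $S$, and such a chain leaves $B_r(S)$ only if $m>r$.

Set $X_0=X^{(0)}$ and $X_r=X^{(r)}-X^{(r-1)}$ for $r\ge1$. Then $X(t)=\sum_rX_r(t)$, and $X_r(t)$ is supported on $B_r(S)$. For every $\Lambda\ge1$,
$$\|X_r(t)\|\le2|S|\,\|X\|\,\Lambda^{-r}e^{2k\lambda\Lambda|t|}.\tag{S3}$$
Taking $\Lambda=2(dk)^3$ gives, for $0\le m\le3$ and $r_0\ge-1$,
$$\sum_{r>r_0}|B_r(S)|^m\|X_r(t)\|\le C\,2^{-r_0}|S|^{m+1}\|X\|e^{C|t|}.\tag{S4}$$

### A.3 Quantum subroutines

A block encoding of a matrix $Y$ is a unitary whose block on the all-zero ancilla state is $Y$. The following facts are used only to bound the running time.

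1. Evolution under a bounded-degree interaction of bounded width on $m$ qubits can be implemented within error $\zeta$ using $\operatorname{poly}(m,|t|,1/\zeta)$ gates (Lloyd, 1996).
2. Circuits for unitaries $U_j$ give a block encoding of $\sum_jc_jU_j/\sum_j|c_j|$ with polynomial overhead (Gilyén et al., 2019).
3. If $a>1$ and $\|aY\|\le2/3$, then $O\{a\log(a/\zeta)\}$ uses of a block encoding of $Y$ and its inverse give one of $aY$ within error $\zeta$ (uniform singular value amplification; Gilyén et al., 2019).
4. The Hadamard test on a block encoding of a Hermitian $Y$ implements the measurement with effects $(I\pm Y)/2$.

## B Proofs

### B.1 Proofs of Propositions and Lemmas

**Proof of Proposition 1.** (i) We have $\langle PQ,[V,Q]\rangle=\rho(QPVQ)-\rho(QPQV)$. For a string $R$, the average of $QRQ$ over $Q$ is $R$ if $R$ acts trivially on $S$, and zero otherwise. The second term therefore averages to zero, and the first averages to (1).

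(ii) Denote the estimates by $\hat m_P$ and $\hat\rho(P)$. We may take them real, with $|\hat\rho(P)|\le1$. Put $e_q=(4d)^{k-q}\gamma$. In decreasing order of the weight $q$ of $P$, set
$$\bar v_P=\hat m_P-\sum_{P'\sqsupseteq P,\,P'\ne P}\hat v_{P'}\hat\rho(PP'),\qquad\hat v_P=\bar v_P\,\mathbf 1\{|\bar v_P|>e_q\}.$$
We claim that $|\bar v_P-v_P|\le e_q$. This implies that $\hat v_P=0$ whenever $v_P=0$, and that $|\hat v_P-v_P|\le2e_q$.

The claim is immediate for $q=k$. Suppose it holds for larger weights. At most $d$ strings $P'$ then contribute, and
$$|\bar v_P-v_P|\le\gamma+d(2e_{q+1}+\gamma)\le4de_{q+1}=e_q.\qquad\square$$

**Proof of Proposition 2.** By (2), $\ell(X;A,u)=\|A-X\|_\rho^2+\langle X,e^{u-K}X\rangle$. Take an orthonormal eigenbasis of $K$. If $A$ and $X$ have coordinates $a$ and $c$ along an eigenvector with eigenvalue $\omega$, its contribution is
$$|a-c|^2+e^{u-\omega}|c|^2=\operatorname{expit}(u-\omega)|a|^2+(1+e^{u-\omega})\,|c-\operatorname{expit}(\omega-u)a|^2.\tag{S5}$$
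This identifies the minimizer and shows that $L(A,u)=\langle A,\operatorname{expit}(u-K)A\rangle$.

Let $Z$ be a standard logistic variable, so that $\mathbb E|Z|\le2$. Then
$$\int_{-U}^U\{\operatorname{expit}(u)-\operatorname{expit}(u-\omega)\}\,du=\int_0^\omega\mathbb P(|Z+y|\le U)\,dy.$$
By Markov's inequality, this differs from $\omega$ by at most $|\omega|(2+|\omega|)/U\le2(1+\omega^2)/U$. Multiplying by $|a|^2$ and summing proves (4). $\square$

**Proof of Lemma 1.** Let $\nu$ be the spectral measure of $K$ at the vector $A$. By (2) and (S1), with $Y=K^mA$,
$$\int\omega^{2m}(1+e^{-\omega})\,d\nu=\rho(Y^\dagger Y)+\rho(YY^\dagger)\le2(w_02^{w_0})^2b^{2m}(m!)^2.$$
Since $\sum_m(m!)^2/(2m)!\le2$, it follows that
$$\int\cosh(\omega/b)(1+e^{-\omega})\,d\nu\le4(w_02^{w_0})^2.$$

Let $h(\omega)=\cosh(\omega/b)^{-1/2}$. Polynomials are dense, in the norm $\sup|fh|$, among continuous $f$ for which $fh$ vanishes at infinity. This is Bernstein's weighted approximation theorem, and the proof is short. A functional annihilating the polynomials is given by a finite signed measure $\mu$ such that all moments of $h\mu$ vanish. The Fourier transform of $h\mu$ is analytic in a strip and has zero Taylor series, so $\mu=0$.

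The functions $\operatorname{expit}(\cdot-u)$, $|u|\le U$, form a compact set in this norm. Given $\zeta>0$, a finite family of polynomials therefore approximates each of them within $\zeta$. The family depends only on $b,U,\zeta$. For the appropriate member $q$, (S5) gives
$$\ell(q(K)A;A,u)-L(A,u)\le4e^U(w_02^{w_0})^2\zeta^2.$$
Choose $\zeta$ to make this at most $\gamma$. By (S1), all the operators $q(K)A$ lie in $\mathcal A_w(x)$ for a single $w$. $\square$

In the next two proofs, $D=\operatorname{ad}_V$, so that $[K,D]=\operatorname{ad}_{[H,V]}$. We call a quantity *negligible* if it can be made smaller than any prescribed positive number by taking $w$ large and $\xi$ small, uniformly in $n,\Gamma,H,V$ and $x$.

**Proof of Proposition 3.** Let $\alpha_\tau Y=e^{i\tau V}Ye^{-i\tau V}$ for $|\tau|\le\tau_0=1/(2b)$.

*Step 1 (the nudge nearly preserves the state).* Fix $w_1$ and let $Y\in\mathcal A_{w_1}(x)$. We have
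$$\rho(\alpha_\tau Y)-\rho(Y)=\sum_{m\ge1}\frac{(i\tau)^m}{m!}\rho(D^mY).$$
By (S1), the $m$th term has modulus at most $w_12^{w_1}2^{-m}$. If $w_1+mk\le w$, the hypothesis applies to every string in $D^{m-1}Y$, and the bound improves to $\xi w_12^{w_1}2^{-m}$. The sum is therefore negligible, uniformly in $Y$ and $\tau$.

*Step 2 (comparison of the losses).* Fix $w_2$ and $\zeta>0$, and let $A\in\mathcal A_{w_2}(x)$. Define the real function $f(\tau)=\mathcal E(\alpha_\tau A)$. By (S1) and the power series of $\alpha_\tau$, the operators $\alpha_\tau D^jA$ and $K\alpha_\tau D^jA$ have bounded norms for $j\le2$. Hence $|f''|\le C_1$ on $[-\tau_0,\tau_0]$, where $C_1$ depends only on $w_2,k,\lambda$. For the same reason, we can fix $U$ so that the error in (4) is at most $\zeta$ for every $\alpha_\tau A$.

For $|u|\le U$, Lemma 1 gives $X_u$ in a fixed class $\mathcal A_{w_3}(x)$ with
$$\ell(X_u;A,u)\le L(A,u)+\zeta/U.$$
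Since $\alpha_\tau$ preserves products and adjoints,
$$L(\alpha_\tau A,u)\le\ell(\alpha_\tau X_u;\alpha_\tau A,u)=\rho\big[\alpha_\tau\{(A-X_u)^\dagger(A-X_u)+e^uX_uX_u^\dagger\}\big].$$
The operator in braces lies in a fixed class $\mathcal A_{w_1}(x)$, as does $A^\dagger A$. By Step 1, for $w$ large and $\xi$ small,
$$L(\alpha_\tau A,u)\le L(A,u)+2\zeta/U,\qquad\|\alpha_\tau A\|_\rho^2\ge\|A\|_\rho^2-\zeta/U.$$
Applying (4) to $A$ and to $\alpha_\tau A$ gives $f(\tau)\ge f(0)-8\zeta$ for all $|\tau|\le\tau_0$.

*Step 3 (differentiation).* Using both signs of $\tau$, Taylor's theorem gives
$$|f'(0)|\le8\zeta/\tau+C_1\tau/2\qquad(0<\tau\le\tau_0).$$
Choosing first $\tau$ and then $\zeta$ shows that $f'(0)$ is negligible. Since $D$ is a derivation and $D(A^\dagger)=-(DA)^\dagger$,
$$f'(0)=i\{\langle A,KDA\rangle-\langle DA,KA\rangle\}=i\big[\langle A,[K,D]A\rangle+\rho\{D(A^\dagger\cdot KA)\}\big].$$
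The last term is negligible by hypothesis. Thus $\langle A,[K,D]A\rangle$ is negligible uniformly on each fixed class $\mathcal A_{w_2}(x)$.

Every sesquilinear form $s$ satisfies
$$s(B,A)=\tfrac14\sum_{j=0}^3i^j\,s(A+i^jB,A+i^jB).\tag{S6}$$
So $\langle B,[K,D]A\rangle$ is negligible for $A$ and $B$ in any fixed class. Take $A\in\mathcal A_{w_0}(x)$ and $B=[K,D]A$, which lies in a fixed class by (S1). $\square$

**Proof of Proposition 4.** The components of $J_H(V)$ coming from (5) are $\rho([V,Q])$. Proposition 3 therefore applies at every qubit. Let $A$ be a Pauli matrix on $x$, and let $A(t)=e^{itK}A$.

*Step 1 (the derivative of the dynamics).* By Duhamel's formula, the derivative of $e^{it(K+sD)}A$ at $s=0$ is
$$\dot A(t)=i\int_0^te^{i(t-t_1)K}DA(t_1)\,dt_1.\tag{S7}$$
The integrand equals $e^{itK}DA$ at $t_1=0$, and its derivative in $t_1$ is $-ie^{i(t-t_1)K}[K,D]A(t_1)$. Hence
$$\dot A(t)=it\,e^{itK}DA+E(t),\qquad E(t)=\int_0^t(t-t_1)e^{i(t-t_1)K}[K,D]A(t_1)\,dt_1.$$
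The operator $E(t)$ is Hermitian, because $[H,V]$ is anti-Hermitian.

*Step 2 (the remainder).* Applying (S2) twice and then (S4) gives
$$\|[K,D]A(t)\|_\rho\le\|[K,D]A^{(r)}(t)\|_\rho+C2^{-r}e^{C|t|}.$$
The operator $A^{(r)}(t)$ has norm one and acts on a connected set of at most $(dk)^r$ qubits containing $x$. It therefore lies in $\mathcal A_{w_0}(x)$ with $w_0=4^{(dk)^r}$, for every $t$. For fixed $r$, Proposition 3 makes the first term negligible uniformly in $t$.

The map $e^{itK}$ preserves $\|\cdot\|_\rho$. Choosing $r$ first, we conclude that
$$\int e^{-t^2/2}\|E(t)\|_\rho\,dt\quad\text{is negligible.}$$

*Step 3 (positivity).* Write $DA=\sum_Oc_OO$, where $O\in\mathcal P_k(x)$ and $\sum|c_O|\le2\lambda$. Combining the components of $J_H(V)$ from (6) with weights $\bar c_O$ gives
$$\left|\int\big[g_0(t)\rho\{(DA)^\dagger\dot A(t)\}-g_1(t)\rho\{\dot A(t)(DA)^\dagger\}\big]dt\right|\le2\lambda\xi.$$
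By (2), the term $it\,e^{itK}DA$ contributes
$$\langle DA,\{F_0'(K)-e^{-K}F_1'(K)\}DA\rangle=-\langle DA,e^{-K^2/2}DA\rangle.$$
Since $E(t)$ is Hermitian, the Cauchy–Schwarz inequality bounds its contribution by $4\lambda\int e^{-t^2/2}\|E(t)\|_\rho\,dt$. Thus $\langle DA,e^{-K^2/2}DA\rangle$ is negligible.

For every $M>0$, splitting the spectrum at $|\omega|=M$ gives
$$\|DA\|_\rho^2\le e^{M^2/2}\langle DA,e^{-K^2/2}DA\rangle+\|KDA\|^2/M^2.$$
The norm $\|KDA\|$ is bounded by (S1). Choosing $M$ first shows that $\|DA\|_\rho$ is negligible.

*Step 4 (from one qubit to $k$).* Let $R\in\mathcal T\cup\{I\}$ and put $R_M=e^{-K^2/(2M^2)}R$. Then $\|R-R_M\|_\rho\le\|K^2R\|/(2M^2)\le C/M^2$. Also,
$$\rho^{-1/2}R_M\rho^{1/2}=e^{M^2/8}\,e^{-(K-M^2/2)^2/(2M^2)}R.$$
This has operator norm at most $e^{M^2/8}$, because the Gaussian factor is an average of the isometries $e^{it(K-M^2/2)}$. Now $\|Y\|_\rho$ is the Hilbert–Schmidt norm of $Y\rho^{1/2}$, so
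$$\|(DA)R\|_\rho\le e^{M^2/8}\|DA\|_\rho+2\lambda C/M^2.$$
Hence $\|(DA)R\|_\rho$ is negligible.

For $Q\in\mathcal T$, the Leibniz rule writes $DQ$ as a sum of at most $k$ terms $R'(DA)R$, with $R'$ unitary and $A$ a single-qubit Pauli matrix. Left multiplication by a unitary preserves $\|\cdot\|_\rho$. So $\|DQ\|_\rho$ is negligible, and by Proposition 1(i) so is every $m_P(V)$. $\square$

**Proof of Lemma 2.** The functions (5) are linear in $G$, so only (6) needs attention. Every $G$ on the segment from $H$ to $H'$ has degree at most $d$ and width at most $\lambda$. Let $V$ and $V'$ have width at most $\lambda$.

The mixed second derivative of $e^{it\operatorname{ad}_G}A$ in these directions is a sum of two integrals over triangles of area $t^2/2$. Up to sign and the order of $V$ and $V'$, the integrands are
$$e^{it_3\operatorname{ad}_G}\operatorname{ad}_V\,e^{it_2\operatorname{ad}_G}\operatorname{ad}_{V'}\,e^{it_1\operatorname{ad}_G}A,\qquad|t_1|,|t_2|,|t_3|\le|t|.$$
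For $X$ supported on $S$, (S2) and (S4) give
$$\|\operatorname{ad}_Ve^{it_2\operatorname{ad}_G}X\|\le C|S|^2\|X\|e^{C|t|}.$$
Apply this to each summand of $[V',A_r(t_1)]$ and use (S2) again. The integrand then has norm at most
$$Ce^{C|t|}\sum_r|B_r(x)|^3\|A_r(t_1)\|\le C'e^{C'|t|}.$$
Integrating against $|g_j(t)|$ shows that the mixed second derivatives of (6) are uniformly bounded along the segment. Both claims follow from Taylor's theorem and $\Psi(H)=0$. $\square$

**Proof of Lemma 3.** For (5), the derivative is $\rho([V,Q])$, which is covered by (S1) and (7).

For (6), use (S7) with $H'$ in place of $H$. Replace $A(t_1)$ by $A^{(r)}(t_1)$. By (S2) and (S4), the error after integration against $|g_j|$ is at most $C2^{-r}$. Fix $r$ to make it at most $\zeta/3$. Only terms $P$ that meet $B_r(x)$ remain, and their coefficients have total mass at most $\lambda(dk)^r$.

For each such $P$, truncate the outer evolution to the $r'$-neighborhood of $B_r(x)\cup\operatorname{supp}P$. By (S4), the total integrated error is at most $C_r2^{-r'}$. Fix $r'$ to make it at most $\zeta/3$.

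The coefficient of $v_P$ is now the expectation of a known matrix of bounded norm. This matrix acts within a connected set of bounded size containing $x$. Quadrature, Pauli expansion and (7) evaluate all these expectations within $\zeta/\{3\lambda(dk)^r\}$, which defines $\hat J$. $\square$

**Proof of Lemma 4.** The components (5) are again covered by (S1) and (7). For (6), let balls refer to the known interaction $H'$, and put $\Lambda=2(dk)^{k+2}$.

*Step 1 (decomposition by radius).* We have $F_j(\operatorname{ad}_{H'})A=\sum_rX_{j,r}$, where $X_{j,r}=\int g_j(t)A_r(t)\,dt$ is supported on $B_r(x)$. Split $O=O_{\rm in}\otimes O_{\rm out}$ along this ball, and write
$$O_{\rm in}X_{0,r}-X_{1,r}O_{\rm in}=Y_{r,0}+iY_{r,1}$$
with $Y_{r,0}$ and $Y_{r,1}$ Hermitian. By (S3) and the Gaussian decay of $g_j$, both have norm at most $a_r=C\Lambda^{-r}$. Moreover,
$$\Psi_{O,A}(H')=\sum_{r\ge0}\sum_{h=0}^1i^h\,\rho(Y_{r,h}\otimes O_{\rm out}).\tag{S8}$$
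Discarding the terms with $r>r_*$ changes this by at most $\zeta\eta/4$, for some $r_*$ with $\Lambda^{r_*}\le C/\eta$.

*Step 2 (one measurement for all components).* On each copy, do the following.

1. Draw $r\ge0$ with probability $2^{-r-1}$. If $r>r_*$, record zero for every component.
2. Color the qubits greedily with at most $(dk)^{2r}$ colors, so that qubits of equal color have disjoint $r$-balls. Choose a color uniformly, and activate each qubit of that color independently with probability $1/2$.
3. At each active $x$, choose uniformly a Pauli matrix $A$, an index $h\in\{0,1\}$, and a string $O_{\rm in}$ of weight at most $k$ on $B_r(x)$. Measure the ball with effects $\{I\pm Y_{r,h}/(2a_r)\}/2$ and outcomes $\pm1$.
4. Measure every qubit outside the active balls in a uniform Pauli basis.

Say that a summand of (S8) is *observed* if its radius is drawn, its center is active with the matching $(A,h,O_{\rm in})$, and every qubit of $O_{\rm out}$ is measured in the matching basis. Each qubit of $O_{\rm out}$ belongs to at most one ball of the chosen color, and that ball is not $B_r(x)$. The probability $p$ of being observed is therefore known, and
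$$p\ge2^{-r-1}(dk)^{-2r}\cdot\tfrac1{12}\{4(dk)^r\}^{-k}\cdot6^{-k}\ge c\Lambda^{-r}.$$

When a summand is observed, record $2i^ha_r/p$ times the product of the outcomes for its ball and for $O_{\rm out}$. Otherwise record zero. For each component of (6), at most one summand is observed. The recorded variable is thus bounded by a constant, and its mean is the truncated sum (S8). Hoeffding's inequality and a union bound over polynomially many components give sampling error at most $\zeta\eta/2$ from $C\eta^{-2}\log(n/\delta)$ copies.

*Step 3 (implementation).* Each ball has at most $C/\eta$ qubits, and $1/a_r\le C/\eta$. The operator $Y_{r,h}$ is an integral of products of Pauli strings and evolutions within the ball, with bounded total weight and Gaussian tails. Discretize the integral and apply the subroutines of Section A.3. This implements the measurement within error $c\zeta\eta$ using $C\operatorname{poly}(1/\eta)$ gates. Each recorded variable involves only one ball and at most $k$ further qubits, so its additional bias can be made at most $\zeta\eta/4$. $\square$

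### B.2 Proofs of Theorems

**Proof of Theorem 1.** By Proposition 1(i) and (S6), $m_P(H)$ is a linear combination of shift effects whose coefficients have total modulus one. The operators involved are $A=Q+i^jPQ\in\mathcal A_{2k}(x)$, with $x\in\operatorname{supp}P$. It suffices to estimate each $\mathcal E(A)$ within $\gamma$.

Choose $U$ so that the error in (4) is at most $\gamma/4$. The integrand is Lipschitz in $u$ with an absolute constant, so a fixed Riemann sum adds error at most $\gamma/4$. Choose $w\ge2k$ by Lemma 1, so that restricting (3) to $\mathcal A_w(x)$ changes each value by at most $\gamma/(8U)$.

By (7), we can estimate every entry $\rho(QQ')$, for $Q,Q'\in\mathcal P_w(x)$, within $\zeta$. The true Gram matrix is positive semidefinite. Semidefinite programming therefore finds a positive semidefinite matrix within $2\zeta$ of the estimate entrywise, and hence within $3\zeta$ of the truth.

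The resulting empirical loss is convex in the coefficients of $X$. On $\mathcal A_w(x)$ it differs from (3) by at most $3\zeta(4+e^U)w^2$. The estimate of $\|A\|_\rho^2$ has error at most $3\zeta w^2$. Take $\zeta$ and the optimization tolerance to be small enough constants that these errors contribute at most $\gamma/4$ to the sum. The total error is then at most $\gamma$. All the programs have polynomial size, and (7) gives the number of copies. $\square$

**Proof of Theorem 2.** *Step 1 (constants and initialization).* Set $\gamma=1/\{4(4d)^{k-1}\}$. Let $w$ and $\xi$ be given by Proposition 4 for accuracy $\gamma/2$, and put $\eta_0=\min\{1,\xi/(10C_0)\}$. Apply Theorem 1, (7), and Proposition 1(ii) for $H/\beta$. This gives an $\eta_0$-pilot from $C\log(n/\delta)$ copies, with probability at least $1-\delta/2$.

*Step 2 (one update halves the error).* Let $H'$ be an $\eta$-pilot with $\eta\le\eta_0$. Apply Lemmas 3 and 4 with $\zeta=\xi/10$. Also estimate every $\rho(P)$, $P\in\mathcal T$, within $\gamma/(2d)$. When these estimates succeed, Lemma 2 gives
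$$\|\hat\Psi/\eta-J_H(V^*)\|_\infty\le\xi/5,\qquad\sup_{\|V\|_{\rm loc}\le d}\|\hat J(V)-J_H(V)\|_\infty\le\xi/5.$$
The true error $V^*$ is feasible in (8), with objective at most $2\xi/5$. Solving (8) to tolerance $\xi/5$ therefore yields
$$\|J_H(\widetilde V-V^*)\|_\infty\le\xi,\qquad\|\widetilde V-V^*\|_{\rm loc}\le2d\le\lambda.$$
By Proposition 4, $|m_P(\widetilde V)-m_P(V^*)|\le\gamma/2$ for every $P$. Evaluating $m_P(\widetilde V)$ from (1) with the estimated expectations adds error at most $\gamma/2$.

Proposition 1(ii) now returns $\hat v$ with $\|\hat v-v^*\|_\infty\le1/2$ and $\operatorname{supp}\hat v\subseteq\operatorname{supp}v^*\subseteq\operatorname{supp}\theta$. Hence $\theta'-\eta\hat v$ defines an $(\eta/2)$-pilot.

*Step 3 (total cost).* Let $\eta_j=2^{-j}\eta_0$, and let $T$ be the first index with $\eta_T\le\varepsilon$. For $0\le j<T$, run the update on fresh copies with conditional failure probability $\delta2^{-(T-j)-1}$. The total failure probability is at most $\delta$. Since $\eta_{T-1}>\varepsilon$ when $T\ge1$, the updates use at most
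$$C\varepsilon^{-2}\sum_{m\ge0}4^{-m}\{\log(n/\delta)+m+2\}\le C'\varepsilon^{-2}\log(n/\delta)$$
copies. If an intermediate estimate violates the degree or coefficient bounds of a pilot, the algorithm stops, so the cost bounds hold in every run.

Every classical computation involves only strings in $\bigcup_x\mathcal P_{w'}(x)$ for some constant $w'$, apart from compiling the circuits of Lemma 4. There are $O(n^{w'})$ such strings in general, and $O(n)$ when $\Gamma$ has bounded degree. The convex programs are solved to constant accuracy in time polynomial in this number. Together with the gate count in Lemma 4, this proves (i).

*Step 4 (lower bound).* Consider $H_0=0$ and $H_x=3\varepsilon\sigma^3_x$ for $x=1,\dots,n$. Their Gibbs states are diagonal, so any measurement of $N$ copies is a randomized function of $N$ classical samples. The Kullback–Leibler divergence of one sample under $H_x$ from one under $H_0$ is at most $\tanh^2(3\varepsilon)\le9\varepsilon^2$.

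The $n+1$ events on which the output is within $\varepsilon$ of each of these Hamiltonians are disjoint. For some $x\ge1$, the corresponding event therefore has probability at most $\delta/n$ under $H_0$, and at least $2/3$ under $H_x$. The data-processing inequality gives
$$9N\varepsilon^2\ge\tfrac23\log(n/\delta)-\log2\ge\tfrac14\log(n/\delta),$$
where the last step uses $n/\delta\ge6$. This proves (ii). $\square$

## References

Anshu, A., Arunachalam, S., Kuwahara, T. and Soleimanifar, M. (2021). Sample-efficient learning of interacting quantum systems. *Nature Physics* 17.

Bairey, E., Arad, I. and Lindner, N. H. (2019). Learning a local Hamiltonian from local measurements. *Physical Review Letters* 122.

Bakshi, A., Liu, A., Moitra, A. and Tang, E. (2024). Learning quantum Hamiltonians at any temperature in polynomial time. *STOC*.

Chen, C.-F., Anshu, A. and Nguyen, Q. T. (2025). Learning quantum Gibbs states locally and efficiently. arXiv:2504.02706.

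Díaz, I., Williams, N., Hoffman, K. L. and Schenck, E. J. (2023). Nonparametric causal effects based on longitudinal modified treatment policies. *Journal of the American Statistical Association* 118.

Gilyén, A., Su, Y., Low, G. H. and Wiebe, N. (2019). Quantum singular value transformation and beyond. *STOC*.

Haah, J., Hastings, M. B., Kothari, R. and Low, G. H. (2021). Quantum algorithm for simulating real time evolution of lattice Hamiltonians. *SIAM Journal on Computing*.

Haah, J., Kothari, R. and Tang, E. (2022). Optimal learning of quantum Hamiltonians from high-temperature Gibbs states. *FOCS*.

Herman, R. H. and Takesaki, M. (1970). States and automorphism groups of operator algebras. *Communications in Mathematical Physics* 19.

Huang, H.-Y., Kueng, R. and Preskill, J. (2020). Predicting many properties of a quantum system from very few measurements. *Nature Physics* 16.

Klivans, A. and Meka, R. (2017). Learning graphical models using multiplicative weights. *FOCS*.

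Kosaki, H. (1986). Relative entropy of states: a variational expression. *Journal of Operator Theory* 16.

Lewis, L., Tang, E. and Wright, J. (2026). Learning the structure of open quantum systems. Preprint.

Lieb, E. H. and Robinson, D. W. (1972). The finite group velocity of quantum spin systems. *Communications in Mathematical Physics* 28.

Lloyd, S. (1996). Universal quantum simulators. *Science* 273.

Lokhov, A. Y., Vuffray, M., Misra, S. and Chertkov, M. (2018). Optimal structure and parameter learning of Ising models. *Science Advances* 4.

Narayanan, S. (2024). Improved algorithms for learning quantum Hamiltonians, via flat polynomials. Preprint.

Pal, S. and Huling, J. D. (2026). Heterogeneous effects of continuous treatments via conditional modified treatment policies. arXiv:2608.20744.

Pusz, W. and Woronowicz, S. L. (1975). Functional calculus for sesquilinear forms and the purification map. *Reports on Mathematical Physics* 8.

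Rhee, C.-H. and Glynn, P. W. (2015). Unbiased estimation with square root convergence for SDE models. *Operations Research* 63.

Santhanam, N. P. and Wainwright, M. J. (2012). Information-theoretic limits of selecting binary graphical models in high dimensions. *IEEE Transactions on Information Theory* 58.

Vuffray, M., Misra, S., Lokhov, A. Y. and Chertkov, M. (2016). Interaction screening: efficient and sample-optimal learning of Ising models. *NeurIPS*.

Wu, S., Sanghavi, S. and Dimakis, A. G. (2019). Sparse logistic regression learns all discrete pairwise graphical models. *NeurIPS*.
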